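\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\sfd}{{\sf d}}
\newcommand{\X}{{\rm X}}
\newcommand{\Hk}{\mathcal H^k}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Regular covering maps and uniform rectifiability]{Regular covering maps\\ and uniform rectifiability in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
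We prove that an Ahlfors $k$-regular metric space is uniformly rectifiable if and only if it is the image of a subset of $\rr^k$ under a single regular (in particular, Lipschitz) map. For $k<n$, the uniformly $k$-rectifiable sets in $\rr^n$ are exactly the $k$-regular subsets of images of regular maps $\rr^k\to\rr^n$. This removes the $A_1$ weight and the extra dimension from the parametrization theorem of David and Semmes. The proof combines a packing inequality, obtained from optimal transport, with a passage from local Lipschitz coverings to a global regular one. A related argument shows that every set of positive measure in $\rr^k$ admits a Lipschitz map onto a ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The theory of \emph{uniform rectifiability} of David and Semmes \cite{DS91,DS93} compares a $k$-dimensional set with $\rr^k$ at all locations and scales. Its parametric conditions are of two kinds:
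\begin{enumerate}
\item[(a)] a \emph{fixed proportion} of each ball of the set is covered by a Lipschitz image,
\item[(b)] the \emph{whole set} is covered by the image of one map with scale-invariant bounds.
\end{enumerate}
For $k=1$ the two are equivalent, the covering object in (b) being a regular curve. F\"assler and Violo \cite[Theorem 1.4]{FV1}, building on work of Hahlomaa and Schul, proved this in complete, doubling and quasiconvex metric spaces, and showed that both properties are detected by geometric lemmas. Here we prove the equivalence of (a) and (b) in every dimension and for arbitrary complete Ahlfors regular metric spaces (Theorem \ref{t:main}). For $k\ge2$ it appears to be new already in Euclidean space.

\subsection{From regular curves to regular images of $\rr^k$}
A Lipschitz map defined on a subset of $\rr^k$ is \emph{regular} if the preimage of every set of diameter $r$ can be covered by a bounded number of balls of radius $r$. On the whole of $\rr^k$ these are the maps studied by David \cite{Da88}, and for $k=1$ they parametrize regular curves.

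David and Semmes \cite{DS91} showed that a uniformly $k$-rectifiable set in $\rr^n$ lies in the image of a map $z\colon\rr^k\to\rr^{n+1}$ which is regular \emph{with respect to a weight}. This means that for some Muckenhoupt weight $\omega\in A_1$,
\[
|\nabla z|\le C\omega^{1/k}\qquad\text{and}\qquad \int_{z^{-1}(B(x,r))}\omega\le Cr^k\quad\text{for all balls }B(x,r).
\]
Such a map need not be Lipschitz. When $k=1$, the weight disappears after reparametrizing by arc length. When $k\ge2$ there is no such reparametrization. As far as we know, it has remained open whether one can take $\omega\equiv1$, and even whether a bounded uniformly rectifiable surface in $\rr^3$ must lie in a single Lipschitz image of a square. We answer both questions affirmatively. Below, $B^k(r)$ is the closed ball of radius $r$ about the origin of $\rr^k$.

\begin{thm}[Characterizations of uniform $k$-rectifiability]\label{t:main}
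Let $k\in\mathbb N$ and let $E$ be a complete $k$-regular metric space. The following conditions are quantitatively equivalent:
\begin{enumerate}
\item\label{i:reg} $E$ is the image of a closed subset of $\rr^k$ under a regular map,
\item\label{i:ball} there is $L\ge1$ such that every ball $B(x,r)$ in $E$ is the image of a subset of $B^k(r)$ under an $L$-Lipschitz map,
\item\label{i:bpli} $E$ has big pieces of Lipschitz images of subsets of $\rr^k$.
\end{enumerate}
If $E$ is a subset of a real Banach space $Y$ with $\dim Y>k$, they are also quantitatively equivalent to:
\begin{enumerate}\setcounter{enumi}{3}
\item\label{i:full} $E$ is contained in the image of a regular map $\rr^k\to Y$.
\end{enumerate}
\end{thm}

``Quantitatively'' means that the constants in one condition depend only on those in another, on $k$, and on the regularity constant of $E$. In particular they do not depend on $Y$, and one can always take $Y=\ell^\infty$.

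Condition \eqref{i:bpli} is the definition of uniform rectifiability. The content of the theorem is that it implies the other three. By \cite[Corollary 1.2]{Sch09} and \cite[Theorem B]{BHS}, one may add to the list big pieces of bi-Lipschitz images and the Gromov--Hausdorff bilateral weak geometric lemma. In $\rr^n$ we obtain a characterization in terms of the numbers
\[
\beta(x,r)^2:=\inf_V\ r^{-k}\int_{E\cap B(x,r)}\Big(\frac{\dist(y,V)}{r}\Big)^2d\Hk(y),
\]
where $V$ ranges over the affine $k$-planes.

\begin{cor}[Geometric lemma and regular images]\label{c:euclid}
Let $1\le k<n$. A closed $k$-regular set $E\subset\rr^n$ is contained in the image of a regular map $\rr^k\to\rr^n$ if and only if there is a constant $C$ such that
\begin{equation}\label{eq:glem}
\int_{E\cap B(x_0,R)}\int_0^R\beta(x,r)^2\,\frac{dr}{r}\,d\Hk(x)\le CR^k,\qquad x_0\in E,\ R>0.
\end{equation}
\end{cor}

One cannot replace ``regular'' by ``bi-Lipschitz'', as the sphere in $\rr^{k+1}$ shows.

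\subsection{From optimal transport to Lipschitz coverings}
A set is a $1$-Lipschitz image of a subset of $B^k(R)$ exactly when it can be placed in $B^k(R)$ without decreasing any distance. We call the least such $R$ its \emph{span}.

The obvious approach to \eqref{i:ball} is to cover most of a ball by a Lipschitz image, cover the remainder by small balls, and iterate. The difficulty is that each small ball needs more room in the parameter space than is available near its position. Making this room locally costs a constant factor in every generation.

We make room for all the small balls at once. Optimal transport divides a Euclidean ball into convex cells of prescribed volumes, arranged monotonically with respect to the prescribed positions. The cells may be extremely thin. This does no harm, because the parameter set of a small ball can be cut into pieces and spread along its cell. The result is a packing inequality (Proposition \ref{p:packing}) in which the spans of the small balls are summed in $\ell^k$, and this term can be absorbed. A second argument (Theorem \ref{t:local-global}) turns the local coverings into a global regular one.

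A transport map can also be used to avoid a set instead of making room for it. This gives Lipschitz maps in the opposite direction.

\begin{thm}[Lipschitz maps onto balls]\label{t:onto}
Let $A\subset B^k(R)$ be a compact set with $|A|\ge\theta|B^k(R)|$, where $\theta>0$. Then there is a $1$-Lipschitz map from $A$ onto $B^k(\theta R/(2k))$.
\end{thm}

Laczkovich \cite{La} asked whether every set of positive measure in $\rr^k$ has a Lipschitz map onto a ball. For $k=2$ this was proved by Preiss; see \cite{Mat,ACP}. We do not know of an earlier proof for $k\ge3$. Theorem \ref{t:main} does not depend on Theorem \ref{t:onto}. Together they show that a ball in a uniformly rectifiable space is comparable to a Euclidean ball through Lipschitz surjections in both directions (Corollary \ref{c:onto}).

\subsection{Relation to previous work}

\subsubsection{Coverings of uniformly rectifiable sets}
It was known that a proportion $1-\varepsilon$ of each ball can be covered by one bi-Lipschitz image, with a constant depending on $\varepsilon$; see \cite{DS91} for $\rr^n$ and \cite{BHS} for metric spaces. Step 1 of the proof of Theorem \ref{t:cover} is a variant of the standard iteration behind such results. Theorem \ref{t:main} says that for Lipschitz images one can take $\varepsilon=0$. The weight in \cite{DS91} cannot in general be removed by a quasiconformal change of variables, since Bishop \cite{Bi} found an $A_1$ weight that is not comparable to any quasiconformal Jacobian. Our maps avoid this obstruction by cutting the set into pieces. Supersets with a different property, a Poincar\'e inequality, were recently constructed by Hyde, Villa and Violo \cite{HVV}.

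\subsubsection{Lipschitz images of cubes}
Sufficient conditions for a space to be a Lipschitz image of a subset of a cube were given by Badger and Schul \cite{BS} and by Balka and Keleti \cite{BK}. The construction in \cite{BS}, which packs cubes hierarchically, is the closest precursor of Proposition \ref{p:packing}. Those criteria are designed for sets of dimension less than $k$, whereas we work in the critical dimension. We treat the scale-invariant covering problem only, and do not characterize arbitrary subsets of Lipschitz images of a cube.

\subsubsection{From local to global coverings}
Theorem \ref{t:local-global} and Corollary \ref{c:local-global} are $k$-dimensional counterparts of \cite[Theorem 3.1 and Corollary 3.2]{FV1}. From there we take the idea of replacing a wasteful part of a covering by a local one. In \cite{FV1} the replacement is applied to a continuum of minimal length. We perform it one scale at a time.

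\subsubsection{Tools from convex analysis}
The cells in Lemma \ref{l:cells} are classical; see \cite{AHA}. The fact that the identity plus a monotone map does not decrease distances is the basis of Minty's work \cite{Mi}. The proof of Theorem \ref{t:onto} uses Brenier's theorem \cite{Br} and the contact set method familiar from the Alexandrov--Bakelman--Pucci estimate \cite{CC}.

\smallskip
\textbf{Structure of the paper.} Section \ref{s:prelim} fixes the terminology and introduces the span. In Section \ref{s:global} we pass from local Lipschitz coverings to regular maps, first on a subset of $\rr^k$ and then on all of $\rr^k$. Section \ref{s:UR} produces the local coverings and completes the proofs of Theorem \ref{t:main} and Corollary \ref{c:euclid}. Theorem \ref{t:onto} is proved in Section \ref{s:onto}. Appendix \ref{s:app} contains a triangulation lemma.

\section{Preliminaries}\label{s:prelim}

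\textbf{Notation.} The integer $k\ge1$ is fixed. All balls $B(x,r)$ are closed. We write $|\cdot|$ for both the Euclidean norm and Lebesgue measure, and set $\omega_k:=|B^k(1)|$. A set is \emph{$r$-separated} if its points have mutual distances at least $r$. The notation $a\lesssim b$ means $a\le Cb$, where the dependence of $C$ is specified in each proof.

\subsection{Standard quantitative notions}

\begin{definition}[$k$-regular spaces]
A metric space $(E,\sfd)$ with $\diam E>0$ is \emph{$k$-regular} with constant $C_E$ if
\[
C_E^{-1}r^k\le\Hk(B(x,r))\le C_Er^k,\qquad x\in E,\ 0<r<2\diam E.
\]
\end{definition}
The upper bound then holds for all $r>0$.

\begin{definition}[Big pieces]\label{d:bpli}
A $k$-regular space $E$ has \emph{big pieces of Lipschitz images (BPLI)} with constants $\theta,L>0$ if for all $x\in E$ and $0<r<\diam E$ there are a set $A\subset B^k(r)$ and an $L$-Lipschitz map $f\colon A\to E$ with $\Hk(f(A)\cap B(x,r))\ge\theta r^k$. If the maps can be taken $L$-bi-Lipschitz, then $E$ has \emph{big pieces of bi-Lipschitz images (BPBI)}.
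\end{definition}

\begin{definition}[Regular maps]
Let $F\subset\rr^k$ and let $\X$ be a metric space. A map $f\colon F\to\X$ is \emph{regular} with constant $C\ge1$ if it is $C$-Lipschitz and, for every $r>0$, the preimage of every set of diameter at most $r$ can be covered by at most $C$ balls of radius $r$.
\end{definition}

If $\X$ is complete, the continuous extension of a regular map to $\overline F$ is regular, with a constant depending only on $k$ and $C$. Indeed, the new preimage of a set lies in the closure of the old preimage of its $r$-neighborhood.

\subsection{Expanding maps and the span}

\begin{definition}
A map $g$ from a metric space $(A,\sfd)$ to $\rr^k$ is \emph{expanding} if $|g(x)-g(y)|\ge\sfd(x,y)$ for all $x,y\in A$. No continuity is required. The \emph{span} of $A$ is
\[
\sigma(A):=\inf\{R\ge0:\ \text{there is an expanding map }A\to B^k(R)\}\in[0,\infty].
\]
\end{definition}

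The span is monotone under inclusion and finite on finite sets.

\begin{lemma}[Properties of the span]\label{l:span}
Let $A,A'$ be subsets of a metric space, and let $r>0$.
\begin{enumerate}
\item\label{s:fin} $\sigma(A)$ is the supremum of the spans of the finite subsets of $A$, and $\sigma(\overline A)=\sigma(A)$. If $\sigma(A)<\infty$, the infimum defining it is attained.
\item\label{s:lip} $\sigma(A)\le Lr$ if and only if $A$ is the image of a subset of $B^k(r)$ under an $L$-Lipschitz map.
\item\label{s:union} $\sigma(A\cup A')\le\sigma(A)+\sigma(A')+\diam(A\cup A')$.
\item\label{s:cut} Let $\sigma(A)<\infty$ and $N:=\lfloor(1+2\sigma(A)/r)^k\rfloor$. Then $A$ is a disjoint union of $N$ possibly empty sets of span at most $r$. Every $r$-separated subset of $A$ has at most $N$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{s:fin} For finite sets the infimum is attained by compactness. Suppose that all finite subsets of $A$ have span at most $R$. For each finite subset, the maps $A\to B^k(R)$ that are expanding on it form a nonempty closed subset of the compact product $B^k(R)^A$. These closed sets have the finite intersection property, so some map $A\to B^k(R)$ is expanding on all of $A$. For a finite subset of $\overline A$, approximate its points by points of $A$ and pass to a subsequence along which their images converge.

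\eqref{s:lip} An expanding map is injective and has a $1$-Lipschitz inverse. Any right inverse of a $1$-Lipschitz surjection is expanding. The claim follows by scaling.

\eqref{s:union} Map $A$ and $A'\setminus A$ into balls of radii $\sigma(A)$ and $\sigma(A')$ that lie at distance $\diam(A\cup A')$ from each other.

\eqref{s:cut} By comparing volumes, an $r$-separated subset of $B^k(\sigma(A))$ has at most $N$ points. Hence this ball is covered by $N$ balls of radius $r$. Pull both statements back by an expanding map.
\end{proof}

\section{Sufficient conditions for the existence of regular covering maps}\label{s:global}

In this section we consider nonempty metric spaces $K$ such that, for some $M\ge1$,
\begin{equation}\label{eq:local}
\sigma(A)\le M\diam A\qquad\text{for all nonempty }A\subset K.
\end{equation}
No measure is involved. By Lemma \ref{l:span}\eqref{s:lip}, condition \eqref{eq:local} is equivalent to condition \eqref{i:ball} of Theorem \ref{t:main}, up to a factor $2$ in the constants.

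\begin{thm}[From local Lipschitz coverings to a regular parametrization]\label{t:local-global}
If $K$ satisfies \eqref{eq:local}, then there are a set $F\subset\rr^k$ and a regular bijection $f\colon F\to K$, with constant depending only on $k$ and $M$.
\end{thm}

\begin{thm}[Extension of regular maps]\label{t:ext}
Let $Y$ be a real Banach space with $\dim Y>k$, and let $F\subset\rr^k$ be nonempty and closed. Every regular map $f\colon F\to Y$ extends to a regular map $\rr^k\to Y$, with constant depending only on $k$ and the constant of $f$.
\end{thm}

Before proving these results we record their consequence.

\begin{cor}[Subsets of regular images]\label{c:local-global}
A nonempty metric space $K$ satisfies \eqref{eq:local} for some $M$ if and only if it is the image of a subset of $\rr^k$ under a regular map. If $K$ lies in a Banach space $Y$ with $\dim Y>k$, this holds if and only if $K$ is contained in the image of a regular map $\rr^k\to Y$. The equivalences are quantitative.
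\end{cor}

\begin{proof}
If \eqref{eq:local} holds, apply Theorem \ref{t:local-global}. In the Banach space case, extend the map to $\overline F$ and apply Theorem \ref{t:ext}.

Conversely, let $K$ lie in the image of a regular map with constant $C$, and let $A\subset K$ have diameter $r\in(0,\infty)$. Then $A$ is a union of at most $C$ sets, each a $C$-Lipschitz image of a subset of a ball of radius $r$. Parts \eqref{s:lip} and \eqref{s:union} of Lemma \ref{l:span} give $\sigma(A)\le C(C+1)r$.
\end{proof}

\subsection{Construction of regular parametrizations}
We construct $g=f^{-1}$. We need an expanding map $g\colon K\to\rr^k$ such that
\begin{equation}\label{eq:tight}
\text{$g(A)$ is covered by at most $C$ balls of radius $r$ whenever $\diam A\le r$.}
\end{equation}
If \eqref{eq:tight} fails badly on some ball, then the image of that ball contains many well separated points. There is enough room near these points to place the ball again, more economically.

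\begin{proposition}[The bounded case]\label{p:bounded}
Let $K$ be bounded and satisfy \eqref{eq:local}. Then there is an expanding map $g\colon K\to B^k(45(M+1)\diam K)$ that satisfies \eqref{eq:tight} with $C=C(k,M)$.
\end{proposition}

\begin{proof}
Assume first that $K$ is finite and has at least two points. Put
\[
r_n:=32^{-n}\diam K,\qquad N:=\lfloor(1+48M)^k\rfloor.
\]

\smallskip
\noindent\textbf{Step 1: the induction.} We construct maps $g_n\colon K\to\rr^k$, $n\ge0$, with the following properties, the last two being required for $n\ge1$.
\begin{itemize}
\item[$(\mathrm a_n)$] If $|g_n(x)-g_n(y)|<r_n/2$, then $\sfd(x,y)\le|g_n(x)-g_n(y)|$.
\item[$(\mathrm b_n)$] For every $y\in K$ there is $y'\in B(y,4r_n)$ with $|g_n(y)-g_{n-1}(y')|\le r_n/4$.
\item[$(\mathrm c_n)$] For every $x\in K$, the set $g_n(B(x,r_n/2))$ is covered by $N+N^2$ balls of radius $r_n$.
\end{itemize}
Let $g_0$ be an expanding map into $B^k(Mr_0)$. Suppose that $g_{n-1}$ has been constructed, and write $r:=r_n$.

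Call $x\in K$ \emph{heavy} if $B(x,r)$ contains $N$ points whose images under $g_{n-1}$ have mutual distances greater than $r$. Let $x_1,\dots,x_m$ be a maximal family of heavy points with mutual distances greater than $3r$. For each $i$, choose points $y_{i,1},\dots,y_{i,N}\in B(x_i,r)$ as in the definition of heavy. Set
\[
D_i:=B(x_i,3r)\setminus\bigcup_{j<i}B(x_j,3r),\qquad D:=\bigcup_iD_i.
\]
By maximality, $D$ contains all heavy points.

Since $r<r_{n-1}/2$, property $(\mathrm a_{n-1})$ shows that points at distance greater than $r$ have $g_{n-1}$-images at distance greater than $r$. Consequently the points $p_{i,l}:=g_{n-1}(y_{i,l})$ are at distance greater than $r$ from each other and from $g_{n-1}(K\setminus D)$.

We have $\sigma(D_i)\le6Mr$. By Lemma \ref{l:span}\eqref{s:cut}, we can partition $D_i$ into sets $D_{i,1},\dots,D_{i,N}$ of span at most $r/4$. Let $g_n:=g_{n-1}$ on $K\setminus D$. On $D_{i,l}$, let $g_n$ be an expanding map into $B(p_{i,l},r/4)$.

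If $|g_n(x)-g_n(y)|<r/2$, then $x$ and $y$ lie both in $K\setminus D$ or both in the same $D_{i,l}$. This proves $(\mathrm a_n)$. In $(\mathrm b_n)$, take $y'=y$ if $y\notin D$, and $y'=y_{i,l}$ if $y\in D_{i,l}$.

To prove $(\mathrm c_n)$, suppose that $B(x,r/2)\setminus D$ contains a point $y$. Then $y$ is not heavy, so $g_{n-1}(B(y,r))$ is covered by $N$ balls of radius $r$. These balls cover $g_n(B(x,r/2)\setminus D)$. Next, the points $x_i$ for which $D_i$ meets $B(x,r/2)$ form a $3r$-separated set of diameter at most $7r$. By \eqref{eq:local} and Lemma \ref{l:span}\eqref{s:cut} there are at most $N$ of them. Each $g_n(D_i)$ is covered by $N$ balls of radius $r$, and $(\mathrm c_n)$ follows.

\smallskip
\noindent\textbf{Step 2: the final map.} For large $n$ the balls $B(x,r_n)$ are singletons, so there are no heavy points. Thus $g_n$ is eventually equal to a fixed map $g_\infty$, which is injective by $(\mathrm a_n)$. Iterating $(\mathrm b_j)$ over $j>n$, we find for each $y\in K$ and $n\ge0$ a point $y^{(n)}$ with
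\begin{equation}\label{eq:ancestor}
\sfd(y,y^{(n)})\le5r_{n+1},\qquad|g_\infty(y)-g_n(y^{(n)})|\le r_{n+1}/2.
\end{equation}
In particular, $g_\infty(K)\subset B^k((M+1)r_0)$.

Let $x\ne y$ and $t:=|g_\infty(x)-g_\infty(y)|$. If $t\ge r_0/4$, then $\sfd(x,y)\le4t$. Otherwise choose $n\ge0$ with $r_{n+1}/4\le t<r_n/4$. By \eqref{eq:ancestor},
\[
|g_n(x^{(n)})-g_n(y^{(n)})|\le t+r_{n+1}<r_n/2.
\]
Now $(\mathrm a_n)$ and \eqref{eq:ancestor} give $\sfd(x,y)\le t+11r_{n+1}\le45t$. Hence $g:=45g_\infty$ is expanding.

If $n\ge1$ and $y\in B(x,r_n/4)$, then $y^{(n)}\in B(x,r_n/2)$. By $(\mathrm c_n)$ and \eqref{eq:ancestor}, the set $g_\infty(B(x,r_n/4))$ is covered by $N+N^2$ balls of radius $2r_n$. This proves \eqref{eq:tight} for $r\le r_1/4$. For larger $r$, it follows from the bound on $g_\infty(K)$.

\smallskip
\noindent\textbf{Step 3: infinite sets.} We may take $C$ to be an integer. Property \eqref{eq:tight} implies that in every set $A$ of $C+1$ points, two points have images at distance at most $2\diam A$. Conversely, the latter property implies \eqref{eq:tight} with constant $5^kC$. For each fixed $A$ it is a closed condition on $g$ in the product topology. Since \eqref{eq:local} passes to finite subsets of $K$, the compactness argument of Lemma \ref{l:span}\eqref{s:fin} completes the proof.
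\end{proof}

\subsubsection{The unbounded case}

\begin{proof}[Proof of Theorem \ref{t:local-global}]
Fix $x_0\in K$ and let
\[
K_j:=\{x\in K:\ 2^j\le\sfd(x,x_0)<2^{j+1}\},\qquad j\in\zz.
\]
Put $R:=180(M+1)$. Proposition \ref{p:bounded} gives expanding maps $g_j\colon K_j\to B^k(2^jR)$ satisfying \eqref{eq:tight}. Fix a unit vector $e$, and define $g(x_0):=0$ and $g:=g_j+10R\,2^je$ on $K_j$.

For $y\in K_j$ we have $\sfd(y,x_0)\le|g(y)|\le11R\,\sfd(y,x_0)$. If $x\in K_i$ with $i<j$, then $|g(x)-g(y)|\ge3R\,2^j\ge\sfd(x,y)$. Thus $g$ is expanding.

Let $\diam A\le r$. The set $A\cap B(x_0,r)$ is mapped into $B^k(11Rr)$, and the rest of $A$ meets at most two of the sets $K_j$. Hence $g$ satisfies \eqref{eq:tight}, and $f:=g^{-1}$ is regular.
\end{proof}

\subsection{Extension to the whole of $\rr^k$}
We use a piecewise affine Whitney extension. It could fail to be regular for two reasons: a simplex might degenerate, or simplices of many different sizes might pass through one small ball. A parity condition on the values at the vertices excludes both. The following lemma is proved in Appendix \ref{s:app}.

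\begin{lemma}[Whitney triangulation]\label{l:tri}
Let $\emptyset\ne F\subsetneq\rr^k$ be closed and let $\delta:=\dist(\cdot,F)$. Then $\rr^k\setminus F$ has a locally finite triangulation, with a \emph{type} in $\{0,\dots,k\}$ assigned to each vertex, such that for every $k$-simplex $T$:
\begin{enumerate}
\item $T$ has exactly one vertex of each type,
\item $\max_T\delta\le5\min_T\delta$,
\item $T$ is a translate of $\ell T_0$, where $T_0$ belongs to a finite family of simplices depending only on $k$, and $\ell$ is comparable to $\min_T\delta$ with constants depending only on $k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:ext}]
Implicit constants depend only on $k$ and the constant of $f$. We may assume $F\ne\rr^k$. For $y\in\rr^k$, let $\pi(y)$ be a nearest point of $F$.

By Auerbach's lemma and the Hahn--Banach theorem, there are unit vectors $u_0,\dots,u_k\in Y$ and functionals $u_0^*,\dots,u_k^*$ of norm one with $u_i^*(u_j)=\delta_{ij}$. Set $P:=(u_0^*,\dots,u_k^*)\colon Y\to\rr^{k+1}$, and let $e_0,\dots,e_k$ be the standard basis of $\rr^{k+1}$.

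\smallskip
\noindent\textbf{Step 1: definition of the extension.} Take the triangulation of Lemma \ref{l:tri}. For a vertex $v$, let $h(v)$ be the integer power of $2$ with $h(v)\le\delta(v)<2h(v)$. If $v$ has type $i$, we add to $f(\pi(v))$ a combination of $u_0,\dots,u_k$ to obtain a point $\Phi(v)\in Y$ with
\begin{equation}\label{eq:parity}
P\Phi(v)\in h(v)\,(e_i+2\zz^{k+1}),\qquad\|\Phi(v)-f(\pi(v))\|\le(k+1)h(v).
\end{equation}
Extend $\Phi$ affinely to each simplex, and put $\Phi:=f$ on $F$.

Let $T$ be a $k$-simplex with vertices $v_0,\dots,v_k$, where $v_i$ has type $i$. Set $h_T:=\min_ih(v_i)$. Then $\delta<10h_T$ on $T$, and $h(v_i)/h_T\in\{1,2,4,8\}$. Moreover $\|\Phi(v_i)-\Phi(v_j)\|\lesssim h_T$. By Lemma \ref{l:tri}(3), $\Phi$ is Lipschitz on $T$ with constant $\lesssim1$. We also have
\begin{equation}\label{eq:near}
\|\Phi(y)-f(\pi(y))\|\lesssim\delta(y),\qquad y\in\rr^k.
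\end{equation}
It follows that $\Phi$ is Lipschitz on $\rr^k$ with constant $\lesssim1$. Indeed, for a segment that avoids $F$ we sum over the simplices it crosses. For a segment that meets $F$, we use \eqref{eq:near} to compare its endpoints with a point of $F$ on it.

\smallskip
\noindent\textbf{Step 2: the image of a simplex.} With $T$ as above, put $w_i:=P\Phi(v_i)/h_T\in\zz^{k+1}$. By \eqref{eq:parity}, the matrix with columns $P\Phi(v_i)/h(v_i)$ is congruent to the identity modulo $2$. Therefore
\[
\det(w_0,\dots,w_k)=2^{s_T}m_T,\qquad m_T\text{ odd},\quad s_T\in\{0,\dots,3k\}.
\]
In particular, $w_1-w_0,\dots,w_k-w_0$ are linearly independent. They are integer vectors of length $\lesssim1$, so there are only $\lesssim1$ possibilities for them. Hence
\begin{equation}\label{eq:nondeg}
\|\Phi(y)-\Phi(y')\|\gtrsim|y-y'|,\qquad y,y'\in T.
\end{equation}

Define $a_T\in\zz^{k+1}$ by $a_T\cdot w=\det(w,w_1-w_0,\dots,w_k-w_0)$. Its $\ell^1$-norm is at most a constant $C_1\ge1$ with $C_1\lesssim1$. Since $a_T\cdot w_i=2^{s_T}m_T$ for every $i$, we get
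\begin{equation}\label{eq:plane}
a_T\cdot P\Phi(y)=2^{s_T}h_Tm_T,\qquad y\in T.
\end{equation}

\smallskip
\noindent\textbf{Step 3: regularity.} Let $A\subset Y$ have diameter at most $r$. Put $Z:=\Phi^{-1}(A)$ and $Z_s:=\{y\in Z:\delta(y)\le s\}$. For $s\ge r$, the set $f(\pi(Z_s))$ has diameter $\lesssim s$ by \eqref{eq:near}. The regularity of $f$ then shows that
\begin{equation}\label{eq:Zs}
Z_s\text{ is covered by $\lesssim1$ balls of radius }s,\qquad s\ge r.
\end{equation}
This takes care of $Z_{20C_1r}$. The rest of $Z$ is covered by the family $\mathcal T$ of $k$-simplices $T$ that meet $Z$ and satisfy $h_T>2C_1r$. By \eqref{eq:nondeg}, each set $T\cap Z$ has diameter $\lesssim r$. It remains to show that $\mathcal T$ has $\lesssim1$ members.

Fix $h>2C_1r$. The simplices $T\in\mathcal T$ with $h_T=h$ meet $Z_{10h}$. They have disjoint interiors, diameter $\lesssim h$ and volume $\gtrsim h^k$. By \eqref{eq:Zs} there are $\lesssim1$ of them.

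Suppose that $T,T'\in\mathcal T$ satisfy $a_T=a_{T'}$ and $h_{T'}>2^{3k}h_T$. The right side of \eqref{eq:plane} is an odd multiple of $2^{s_T}h_T$ for $T$, and an even multiple of $2^{s_T}h_T$ for $T'$. The two values therefore differ by at least $h_T$. Since both simplices meet $Z$, the values differ by at most $C_1r<h_T$, a contradiction. So for each of the $\lesssim1$ possible vectors $a_T$, at most $3k+1$ values of $h_T$ occur in $\mathcal T$. This completes the proof.
\end{proof}

\section{Uniformly $k$-rectifiable metric spaces}\label{s:UR}

The purpose of this section is to verify \eqref{eq:local} for uniformly rectifiable spaces.

\begin{thm}[From big pieces to whole balls]\label{t:cover}
Let $E$ be a $k$-regular metric space with constant $C_E$ that has BPLI with constants $\theta,L$. Then $E$ satisfies \eqref{eq:local} with $M$ depending only on $k$, $C_E$, $\theta$ and $L$.
\end{thm}

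\begin{proof}[Proof of Theorem \ref{t:main} using Theorem \ref{t:cover}]
Theorem \ref{t:cover} and Lemma \ref{l:span}\eqref{s:lip} show that \eqref{i:bpli} implies \eqref{i:ball}. The converse follows from the lower bound $\Hk(B(x,r))\ge C_E^{-1}r^k$. Corollary \ref{c:local-global} shows that \eqref{i:ball} is equivalent to \eqref{i:reg} and, in the Banach space setting, to \eqref{i:full}. In \eqref{i:reg} the domain can be replaced by its closure because $E$ is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:euclid}]
By the theorem of David and Semmes \cite{DS91,DS93}, a closed $k$-regular set in $\rr^n$ satisfies \eqref{eq:glem} if and only if it has BPLI. Apply Theorem \ref{t:main} with $Y=\rr^n$.
\end{proof}

\subsection{Covering whole balls}
The proof of Theorem \ref{t:cover} rests on the next inequality, which we prove in Section \ref{ss:packing}. The spans $\sigma(A_i)$ may be far larger than the radii $r_i$, and the constants do not depend on their ratios.

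\begin{proposition}[Packing inequality]\label{p:packing}
Let $z_1,\dots,z_m$ be points in a metric space, and let $r_1,\dots,r_m>0$ satisfy $\sfd(z_i,z_j)\ge r_i+r_j$ for $i\ne j$. If $A_i\subset B(z_i,8r_i)$ for every $i$, then
\[
\sigma\Big(\bigcup_{i=1}^mA_i\Big)\le10\,\sigma(\{z_1,\dots,z_m\})+37\Big(\sum_{i=1}^m\big(r_i+\sigma(A_i)\big)^k\Big)^{1/k}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:cover}]
Fix a finite set $A_0\subset E$ with at least two points. Let $M<\infty$ be the largest value of $\sigma(A)/\diam A$ among the subsets $A\subset A_0$ with at least two points. By Lemma \ref{l:span}\eqref{s:fin}, it suffices to bound $M$ independently of $A_0$. Choose $A$ attaining the maximum, fix $x\in A$, and put $r:=\diam A$.

\smallskip
\noindent\textbf{Step 1: a set of controlled span that almost covers $A$.} We construct closed sets
\[
\{x\}=G_0\subset G_1\subset\dots\subset B(x,2r).
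\]
Suppose that $G_j$ is given. For $y\in A\setminus G_j$, let $t(y):=\dist(y,G_j)\in(0,r]$. Go through these points in order of nonincreasing $t(y)$, and select $y$ if
\[
\sfd(y,y')\ge3\big(t(y)+t(y')\big)\quad\text{for all previously selected }y'.
\]
Denote the selected points by $y_i$, suppressing their dependence on $j$. Put $t_i:=t(y_i)$, and choose $z_i\in G_j$ with $\sfd(y_i,z_i)\le2t_i$. A point that was not selected lies within $6t_i$ of some $y_i$. Therefore
\begin{equation}\label{eq:vitali}
\sfd(z_i,z_{i'})\ge t_i+t_{i'}\quad(i\ne i'),\qquad A\subset G_j\cup\bigcup_iB(z_i,8t_i).
\end{equation}
Set $S_j:=\sum_it_i^k$, with $S_j=0$ if $A\subset G_j$.

The balls $B(y_i,t_i/2)$ are disjoint from each other and from $G_j$. Each lies in $B(z_i,8t_i)\cap B(x,2r)$. By BPLI and parts \eqref{s:fin} and \eqref{s:lip} of Lemma \ref{l:span}, there are closed sets $P_i\subset B(y_i,t_i/2)$ with
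\[
\Hk(P_i)\ge\theta2^{-k}t_i^k,\qquad\sigma(P_i)\le Lt_i.
\]
Define $G_{j+1}:=G_j\cup\bigcup_iP_i$.

Then $\Hk(G_{j+1})\ge\Hk(G_j)+\theta2^{-k}S_j$. Since all the sets $G_j$ lie in $B(x,2r)$, we obtain
\begin{equation}\label{eq:sumS}
\sum_{j\ge0}S_j\le C_1r^k,\qquad C_1:=4^kC_E/\theta.
\end{equation}
The points $z_i$ belong to $G_j$, so Proposition \ref{p:packing} and Lemma \ref{l:span}\eqref{s:union} give
\[
\sigma(G_{j+1})\le11\sigma(G_j)+37(1+L)S_j^{1/k}+4r\le11\sigma(G_j)+C_2r,
\]
where $C_2:=37(1+L)C_1^{1/k}+4$. As $\sigma(G_0)=0$, it follows that $\sigma(G_j)\le11^jC_2r$.

Let $J:=\lceil1184^kC_1\rceil$. By \eqref{eq:sumS}, there is $j<J$ with $S_j^{1/k}\le r/1184$. We fix this $j$ and the corresponding $z_i$ and $t_i$.

\smallskip
\noindent\textbf{Step 2: absorbing the remainder.} The sets $A_i:=A\cap B(z_i,8t_i)$ are subsets of $A_0$, so $\sigma(A_i)\le16Mt_i$ by the definition of $M$. Using \eqref{eq:vitali}, Proposition \ref{p:packing} and Lemma \ref{l:span}\eqref{s:union}, we find
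\[
Mr=\sigma(A)\le11\sigma(G_j)+37(1+16M)S_j^{1/k}+4r\le\big(11^JC_2+5\big)r+\tfrac12Mr.
\]
Since $M$ is finite, $M\le2(11^JC_2+5)$.
\end{proof}

\subsection{Constructing expanding maps into $\rr^k$}\label{ss:packing}
We now prove Proposition \ref{p:packing}. The following lemma is the solution of a semi-discrete transport problem \cite{AHA}. We include its short proof.

\begin{lemma}[Monotone cells]\label{l:cells}
Let $a_1,\dots,a_m\in\rr^k$ be distinct, and let $\mu_1,\dots,\mu_m>0$ have sum $|B^k(\rho)|$. Then there are compact sets $V_i\subset B^k(\rho)$ with $|V_i|=\mu_i$ such that
\begin{equation}\label{eq:mono}
|(a_i+p)-(a_j+p')|\ge|a_i-a_j|,\qquad p\in V_i,\ p'\in V_j.
\end{equation}
\end{lemma}

\begin{proof}
For $w\in\rr^m$, put
\[
H(w):=\int_{B^k(\rho)}\max_i\,(p\cdot a_i-w_i)\,dp+\sum_i\mu_iw_i.
\]
The function $H$ is continuous and is unchanged when the same constant is added to all $w_i$. If $\min_iw_i=0$, then $H(w)\ge\sum_i\mu_iw_i-\rho|B^k(\rho)|\max_i|a_i|$. Hence $H$ attains its minimum at some $w$.

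Let $V_i$ be the set of $p\in B^k(\rho)$ for which the maximum in the integrand is attained at the index $i$. Since the $a_i$ are distinct, these sets overlap only in null sets. Dominated convergence gives $0=\partial_iH(w)=\mu_i-|V_i|$.

For $p\in V_i$ and $p'\in V_j$ we have
\[
p\cdot(a_i-a_j)\ge w_i-w_j\ge p'\cdot(a_i-a_j).
\]
Thus $(p-p')\cdot(a_i-a_j)\ge0$, which implies \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:packing}]
We may assume that the sets $A_i$ are disjoint and have finite span. Let $R:=\sigma(\{z_1,\dots,z_m\})$. Choose points $a_i\in B^k(10R)$ with $|a_i-a_j|\ge10\,\sfd(z_i,z_j)$.

By Lemma \ref{l:span}\eqref{s:cut}, we can partition $A_i$ into sets $A_{i,1},\dots,A_{i,N_i}$ of span at most $r_i$, where $N_i:=\lfloor(1+2\sigma(A_i)/r_i)^k\rfloor$. Apply Lemma \ref{l:cells} with $\mu_i:=\omega_kN_i(18r_i)^k$. The corresponding radius satisfies
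\[
\rho^k=\sum_iN_i(18r_i)^k\le36^k\sum_i\big(r_i+\sigma(A_i)\big)^k.
\]
The balls of radius $18r_i$ centered at a maximal $18r_i$-separated subset of $V_i$ cover $V_i$. Since $|V_i|=\mu_i$, this subset has at least $N_i$ points, whatever the shape of $V_i$. Choose $N_i$ of them and call them $p_{i,1},\dots,p_{i,N_i}$.

Define $g$ on $A_{i,l}$ to be an expanding map into $B(a_i+p_{i,l},r_i)$. We check that $g$ is expanding on $\bigcup_iA_i$. Let $x\in A_{i,l}$ and $y\in A_{j,l'}$ with $(i,l)\ne(j,l')$. If $i=j$, then
\[
|g(x)-g(y)|\ge18r_i-2r_i\ge\sfd(x,y).
\]
If $i\ne j$, then \eqref{eq:mono} and the separation of the points $z_i$ give
\[
|g(x)-g(y)|\ge10\,\sfd(z_i,z_j)-(r_i+r_j)\ge\sfd(z_i,z_j)+8(r_i+r_j)\ge\sfd(x,y).
\]
The image of $g$ lies in $B^k(10R+\rho+\max_ir_i)$, and the proposition follows.
\end{proof}

\section{Lipschitz maps onto balls}\label{s:onto}

We use Brenier's theorem \cite{Br} in the following form. If $\mu$ and $\nu$ are absolutely continuous measures on $\rr^k$ with bounded supports and the same finite positive mass, then there is a convex function $u\colon\rr^k\to\rr\cup\{+\infty\}$, differentiable $\mu$-almost everywhere, whose gradient pushes $\mu$ forward to $\nu$. We write $\partial v(x)$ for the set of subgradients of a convex function $v$ at $x$.

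\begin{proof}[Proof of Theorem \ref{t:onto}]
By scaling, let $R=1$. It suffices to find an expanding map $B^k(\theta/(2k))\to A$. Its inverse extends to a $1$-Lipschitz map on $A$ by Kirszbraun's theorem, and we compose this extension with the nearest point projection onto $B^k(\theta/(2k))$.

Let $U:=\{x:|x|<1\}\setminus A$. This set is open, and we may assume that it is nonempty. Since $(1-\theta)^{1/k}\le1-\theta/k$, we can choose $\kappa>1$ such that
\[
\rho:=(\kappa|U|/\omega_k)^{1/k}<1-\theta/(2k).
\]
Let $u$ be given by Brenier's theorem for $\kappa$ times Lebesgue measure on $U$ and Lebesgue measure on $B^k(\rho)$. The set $U'$ of points $x\in U$ where $u$ is differentiable and $|\nabla u(x)|\le\rho$ has full measure in $U$. Put
\[
v(y):=\sup_{x\in U'}\big[u(x)+\nabla u(x)\cdot(y-x)\big].
\]
Then $v\le u$, so $v$ is a finite, convex, $\rho$-Lipschitz function on $\rr^k$. Moreover $\nabla u(x)\in\partial v(x)$ for $x\in U'$. Hence, for open sets $\Omega\subset U$ and $\Omega^*\subset\rr^k$,
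\begin{equation}\label{eq:MA}
\partial v(\Omega)\subset\Omega^*\quad\Longrightarrow\quad\kappa|\Omega|\le|\Omega^*|.
\end{equation}

For $p\in B^k(\theta/(2k))$, choose a point $x=x(p)$ minimizing $\frac12|y-p|^2-v(y)$ over $y\in\rr^k$. With $q:=x-p$, minimality means that
\begin{equation}\label{eq:touch}
v(y)\le v(x)+q\cdot(y-x)+\tfrac12|y-x|^2,\qquad y\in\rr^k.
\end{equation}
It follows that $\partial v(x)=\{q\}$. In particular $|q|\le\rho$, and so $|x|<1$.

\smallskip
\noindent\textbf{Step 1: $x(p)\in A$.} Suppose instead that $x\in U$. Fix $a\in(1,\kappa^{1/k})$. For $h>0$, let
\[
w(y):=v(x)+q\cdot(y-x)+\tfrac a2|y-x|^2-h,\qquad\Omega:=\{v>w\}.
\]
The open set $\Omega$ contains $x$. By \eqref{eq:touch} it lies in $U$ if $h$ is small.

Let $y_0\in\Omega$ and $\xi\in\partial v(y_0)$. For every $y\notin\Omega$,
\[
w(y_0)-\xi\cdot y_0<v(y_0)-\xi\cdot y_0\le v(y)-\xi\cdot y\le w(y)-\xi\cdot y.
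\]
So $w(y)-\xi\cdot y$ attains its minimum in $\Omega$, which means that $\xi\in\nabla w(\Omega)$. Now \eqref{eq:MA} gives $\kappa|\Omega|\le|\nabla w(\Omega)|=a^k|\Omega|$, a contradiction.

\smallskip
\noindent\textbf{Step 2: the map $p\mapsto x(p)$ is expanding.} Let $x'$ and $q'$ correspond to another point $p'$. Take $y=x+q'-q$ in \eqref{eq:touch}, and use $v(y)\ge v(x')+q'\cdot(y-x')$. This gives
\[
v(x')+q'\cdot(x-x')+\tfrac12|q-q'|^2\le v(x).
\]
Adding the same inequality with the roles of $p$ and $p'$ exchanged, we obtain $|q-q'|^2\le(q-q')\cdot(x-x')$. Therefore
\[
|p-p'|^2=|x-x'|^2-2(q-q')\cdot(x-x')+|q-q'|^2\le|x-x'|^2.\qedhere
\]
\end{proof}

\begin{cor}[Two-sided comparison with Euclidean balls]\label{c:onto}
Let $E$ be a complete $k$-regular metric space with BPLI. There is a constant $C$ such that, for all $x\in E$ and $0<r<\diam E$, the ball $B(x,r)$ is a $C$-Lipschitz image of a subset of $B^k(r)$, and $B^k(r)$ is a $C$-Lipschitz image of $B(x,r)$.
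\end{cor}

\begin{proof}
The first statement is part of Theorem \ref{t:main}. For the second, implicit constants depend on $k$ and on the regularity and BPLI constants of $E$. By \cite[Corollary 1.2]{Sch09}, BPLI implies BPBI. So there are a set $A\subset B^k(r)$ with $|A|\gtrsim r^k$ and a bi-Lipschitz embedding $f\colon A\to B(x,r)$ with constant $\lesssim1$. By completeness we may take $A$ to be compact.

Theorem \ref{t:onto}, followed by a dilation, gives a map from $f(A)$ onto $B^k(r)$ with Lipschitz constant $\lesssim1$. Extend each of its coordinates to $B(x,r)$ by McShane's lemma, and compose with the nearest point projection onto $B^k(r)$.
\end{proof}

\appendix
\section{Whitney triangulations}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:tri}]
Take a Whitney decomposition of $\rr^k\setminus F$ \cite[Chapter VI]{St}. This is a locally finite covering of $\rr^k\setminus F$ by closed dyadic cubes $Q$ with disjoint interiors, such that
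\[
\diam Q\le\dist(Q,F)\le4\diam Q,
\]
and the side lengths of touching cubes differ by a factor of at most $4$. We first turn it into a cell complex.

For $y\notin F$, let $\ell(y)$ be the smallest side length of a Whitney cube containing $y$. Let $c(y)$ be the relatively open face, of any dimension, of the grid of mesh $\ell(y)$ that contains $y$. Every closed cube of this grid that meets $c(y)$ contains it.

We claim that $\ell(y')=\ell(y)$ for $y'\in c(y)$. Clearly $\ell(y')\le\ell(y)$. Suppose that $y'$ lies in a Whitney cube $Q'$ of side length less than $\ell(y)$, and let $Q''\supset Q'$ be the dyadic cube of side length $\ell(y)$. Then $y\in Q''$. Every Whitney cube meeting the interior of $Q''$ is strictly smaller than $Q''$, since otherwise it would contain $Q'$. By local finiteness one of these cubes contains $y$, contrary to the definition of $\ell(y)$.

The cells $c(y)$ therefore partition $\rr^k\setminus F$, and the $k$-dimensional cells are the interiors of the Whitney cubes. If $y'$ lies in the relative boundary of $c(y)$, then $\ell(y')\le\ell(y)$, so $c(y')$ lies in this boundary as well. Thus the boundary of each cell is a finite union of cells of lower dimension.

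Now take the barycentric subdivision. That is, by induction on the dimension, triangulate the closure of each cell as the cone from its center over its triangulated boundary. Give the center of a $j$-dimensional cell the type $j$. Then (1) holds by construction.

Each $k$-simplex $T$ lies in a Whitney cube $Q$, on which $\diam Q\le\delta\le5\diam Q$. This gives (2). If $Q$ has side length $\ell$, the cells contained in $Q$ come from grids of mesh at least $\ell/4$. Hence the vertices of $T$ belong to $Q\cap(\ell/8)\zz^k$, which gives (3).
\end{proof}

\end{document}
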